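\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{pro}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Wf}{W_{\operatorname{f}}}
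\newcommand{\tA}{\widetilde{A}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\RInd}{\operatorname{RInd}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Lt}{\otimes^{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Semi-infinite cohomology and the spectrum of the $\mathscr{W}$-string}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a simply laced simple Lie algebra. We compute the semi-infinite cohomology of its principal $\cW$-algebra with coefficients in a matter Fock module of central charge $\operatorname{rk}\fg$ and a Liouville Fock module, for all integral momenta. As a graded representation, it is the cohomology of polyvector fields on the base affine space. This is the spectrum conjectured by Bouwknegt--McCarthy--Pilch in 1995.

To prove it, we show that categorical Feigin--Fuchs duality turns Liouville modules into line bundles on the Springer resolution. We also obtain the spectrum of the sectors twisted by a nilpotent element, in terms of derived Springer fibers.
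\end{abstract}

\maketitle

\section{Introduction}

The physical states of two-dimensional string theory are the semi-infinite cohomology classes of the Virasoro algebra with coefficients in a tensor product of two Fock modules. One is a matter module of central charge $1$, and the other is a Liouville module of central charge $25$. Soon after Lian and Zuckerman computed this cohomology \cite{LZ1}, it emerged that the answer is geometric. Witten identified its part of ghost number zero with the polynomial functions on a plane \cite{Wi}. The rest consists of polyvector fields on that plane and their duals \cite{WZ}, \cite{LZ2}. Together they form the cohomology of the sheaf of polyvector fields on the punctured plane.

The punctured plane is the base affine space of $SL_2$. After an extensive study of the $\cW_3$-string \cite{BMP1}, \cite{BMP2}, Bouwknegt, McCarthy and Pilch conjectured that the physical states of the $\cW$-string for any simply laced group are described in the same way by its base affine space \cite{BMP3}. They checked this against their results for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$. To our knowledge, no further case has been established.

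Two things stood in the way. First, the cohomology was defined through explicit BRST operators, which were known only in small rank \cite{BLNW}. Second, the calculations relied on a feature of rank one. A Liouville module is a co-Verma module when its momentum lies in one Weyl chamber, and a Verma module when it lies in the opposite one. In higher rank, the other chambers give modules of neither kind. Even in a good chamber one needs resolutions of the simple matter modules, and for $\mathfrak{sl}_3$ these were inferred from computations at low level \cite[\S 4]{BMP1}.

The first obstacle was removed by Dhillon \cite{D}. His idea was to construct semi-infinite cohomology for $\cW$-algebras as a perfect pairing between the categories of modules at complementary levels. The cohomology then computes $\operatorname{Ext}$ groups, and a question at one level can be moved to the other. In this paper we use that idea to remove the second obstacle. We describe matter modules by coherent sheaves, carry the description across the duality, and recognize the Liouville modules of all chambers on the other side.

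\section{Statement of Results}

Let $\fg$ be a simply laced simple complex Lie algebra of rank $\ell$, and $G$ the corresponding simply connected group. Fix a maximal torus $T$ with Lie algebra $\h$. Let $B=TU$ be the Borel subgroup of \emph{negative} roots, and write $\fb=\h\oplus\fn$ and $m=\dim\fn$. Let $P\supset P^+$ be the integral and dominant weights, and $V_\lambda$ the simple $G$-module of highest weight $\lambda$. The line bundle $\OO(\lambda)=G\times^B\C_\lambda$ on $G/B$ has global sections $V_\lambda$ for $\lambda\in P^+$.

Write $\cW^+$ and $\cW^-$ for the principal $\cW$-algebras of $\fg$ at the complementary levels $k+h^\vee=1$ and $k+h^\vee=-1$. Their central charges are $\ell$ and $\ell+48|\rho|^2$. For a $\cW^+$-module $X$ and a $\cW^-$-module $Y$, write $\langle X,Y\rangle$ for the semi-infinite cohomology complex of \cite{D}, and $H^n(X,Y)$ for its cohomology.

\subsection{The spectrum}
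The matter sector is the direct sum $\V$ of the integrable simple $\hat\fg$-modules of level one. It is the sum of the Fock modules for $\cW^+$ with momenta in $P$. The group $G$ acts on $\V$ by $\cW^+$-module automorphisms, and the momenta are its weights.

The Liouville sector consists of the Fock modules $\cL(\Lambda)$ for $\cW^-$, with $\Lambda\in P$. Here $\cL(0)$ is the vacuum module of the Heisenberg algebra, and $\cL(\Lambda)$ has lowest conformal weight $-\frac12(\Lambda,\Lambda+4\rho)$. In the notation of \cite{BMP3}, $\Lambda=-i\Lambda^L$.

\begin{theo}\label{main}
For every $\Lambda\in P$ and every $n$, there is an isomorphism of $G$-modules
$$H^n(\V,\cL(\Lambda))\simeq\bigoplus_{p+q=n}H^p\big(G/B,\ \textstyle\bigwedge^q(\fg/\fn)\otimes\OO(\Lambda)\big).$$
Consequently, as $G\times T$-modules,
$$\bigoplus_{\Lambda\in P}H^n(\V,\cL(\Lambda))\simeq\bigoplus_{p+q=n}H^p\big(G/U,\ \textstyle\bigwedge^qT_{G/U}\big)\simeq\displaystyle\bigoplus_{p+q=n}H^p\big(\fn,\ \OO(G)\otimes\textstyle\bigwedge^q(\fg/\fn)\big).$$
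\end{theo}

The last expression is the one conjectured in \cite{BMP3}. In particular, physical states occur only in degrees $0,\dots,\dim\fg$, and degree zero contains each simple $G$-module exactly once.

The conjecture in \cite{BMP3} also asserts that the isomorphism respects Batalin--Vilkovisky structures. We prove nothing about these structures, which are not part of the construction in \cite{D}. Nor do we compare that construction with the explicit BRST operators in small rank. The only properties of the pairing that enter our argument are Theorem \ref{dh} and Proposition \ref{gen}(1).

\subsection{Liouville modules and the Springer resolution}
Theorem \ref{main} follows from a statement about modules. One can twist the action of $\cW^+$ on $\V$ by any $x\in\fg$, obtaining a module $\V^x$ that depends polynomially on $x$. Hence a $G$-equivariant $\OO(\fg)$-module $M$ gives a $\cW^+$-module
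$$\Phi(M):=(\V\otimes M)^G.$$
Let $\cN\subset\fg$ be the nilpotent cone, and $\widetilde{\cN}=G\times^B\fn$ its Springer resolution. For $\mu\in P$, let $A(\mu)$ be the derived direct image of $\OO(\mu)$ along $\widetilde\cN\to\fg$. Finally, write $\D$ for the duality of \cite{D}, so that $\langle X,Y\rangle\simeq\RHom(\D Y,X)$ for compact $Y$.

\begin{theo}\label{second}
\leavevmode
\begin{enumerate}
\item The functor $\Phi$ is fully faithful on the triangulated category generated by the $A(\mu)$. For $\mu\in P^+$, it sends $A(\mu)$ to a Verma module.
\item For every $\Lambda\in P$, the module $\cL(\Lambda)$ is compact, and
$$\D\cL(\Lambda)\simeq\Phi A(-\Lambda-2\rho)[m].$$
\end{enumerate}
\end{theo}

This also determines the twisted sectors. For $e\in\cN$, let $\mathscr{B}_e$ be the derived fiber of $\widetilde\cN\to\fg$ over $e$.

\begin{cor}\label{twisted}
For $e\in\cN$ and $\Lambda\in P$, we have
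$$\langle\V^e,\cL(\Lambda)\rangle\simeq R\Gamma(\mathscr{B}_e,\OO(\Lambda+2\rho))[-\dim\fb].$$
\end{cor}

\subsection{Earlier work}
Several of our tools are borrowed. The twist by $x$ is Li's $\Delta$-operator \cite{Li}; for related families of modules over spaces of connections, see \cite{FL}. The properties of the $A(\mu)$ in Subsections \ref{sdem} and \ref{sorth} are variants of results of Bezrukavnikov \cite{B1}. Comparing deformed modules in codimension one is a method of Andersen--Jantzen--Soergel \cite{AJS}.

Coherent sheaves on $\cN$ were related to Whittaker sheaves on the affine flag variety by Arkhipov--Bezrukavnikov \cite{AB}, Bezrukavnikov \cite{B2}, and Chen--Dhillon \cite{CD}. Together with the localization theorem of Dhillon--Raskin \cite{DR}, those results make a statement like Theorem \ref{second} natural to expect. We do not use them. Our functor is explicit, and this is what lets us identify the Fock modules.

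\subsection{Organization of the Paper}
Section 3 recalls Feigin--Fuchs duality, and Section 4 proves a determinant formula. Section 5 concerns the sheaves $A(\mu)$ and makes no reference to $\cW$-algebras. The two parts of Theorem \ref{second} are proved in Sections 6 and 7. In Section 8 we deduce Theorem \ref{main} and Corollary \ref{twisted}.

\section{Preliminaries}

We fix conventions here, state what we need from \cite{D}, and extend it slightly.

\subsection{Notation}
We identify $\h$ with $\h^*$ so that roots have square length $2$. Write $\Wf$ for the Weyl group, $w_\circ$ for its longest element, and $W_\mu$ for the stabilizer of $\mu$. Put $\lambda^*=-w_\circ\lambda$, and let $\leqslant$ be the dominance order. Define $p(n)$ by $\sum p(n)q^n=\prod_{j\geqslant1}(1-q^j)^{-\ell}$, with $p(n)=0$ for $n<0$.

Let $R$ be the completion of $\OO(\h)$ at the origin, $\fm$ its maximal ideal, and $y\in\h\otimes R$ the tautological point. The letter $E$ always denotes an $R$-module of finite length, and $E^\vee$ is its linear dual.

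\subsection{Fock and Verma modules}
For what follows, see \cite[Ch.~15]{FBZ}, \cite{FKW}, and \cite{Ar}. Let $\eps=\pm1$. The algebra $\cW^\eps$ is freely generated by fields whose conformal weights are the degrees $d_i$ of basic invariants $f_i\in\OO(\h)^{\Wf}$. The Miura map embeds it in the Heisenberg vertex algebra of $\h$, with currents $J$. It has the following properties.
\begin{itemize}
\item[(M1)] The $i$th generator goes to $f_i(J)$ plus terms of smaller degree in $J$ and its derivatives.
\item[(M2)] For each simple root $\alpha$, the image lies in $\operatorname{Vir}_\alpha\otimes\operatorname{Heis}(\alpha^\perp)$. Here $\operatorname{Vir}_\alpha$ is the Virasoro algebra, in its usual realization by the current of $\alpha$.
\end{itemize}
We label the Fock modules as $F^\eps(\xi)$, $\xi\in\h$, with momentum proportional to $\xi+(1-\eps)\rho$. The scale is chosen so that the following holds.
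\begin{itemize}
\item[(M3)] The Zhu algebra $Z$ of $\cW^\eps$ is $\OO(\h)^{\Wf}$, acting on the top of $F^\eps(\xi)$ by evaluation at $\xi$. This top has conformal weight $\frac{\eps}{2}(|\xi|^2-(1-\eps)^2|\rho|^2)$. The contragredient $F^\eps(\xi)'$ is $F^\eps(-\xi)$.
\end{itemize}
Thus $\cL(\Lambda)=F^-(-\Lambda-2\rho)$.

Let $\Delta^\eps(\xi)$ be the Verma module of highest weight $\xi\in\h/\Wf$, and $L^\eps(\xi)$ its simple quotient. The co-Verma module is $\nabla^\eps(\xi):=\Delta^\eps(-\xi)'$. Verma, co-Verma, and Fock modules all have dimension $p(n)$ at level $n$.

These definitions make sense over $R$. For $\mu\in P$, write $\Delta_R^\eps(\mu)$, $F_R^\eps(\mu)$, $\nabla_R^\eps(\mu)$ for the modules with parameter $\mu+y$. Put
$$\Delta^\eps(\mu;E):=\Delta^\eps_R(\mu)\otimes_RE,$$
and write $E_\mu$ for its top, which is a $Z$-module.

Suppose $X$ is a graded $\cW^\eps\otimes R$-module with finite free graded pieces, whose top has rank one and highest weight $\mu+y$. A generator of the top then gives maps
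\begin{equation}\label{can}
\Delta_R^\eps(\mu)\to X\to\nabla_R^\eps(\mu).
\end{equation}

\subsection{Feigin--Fuchs duality}
Up to sign, our label $\xi$ is the label $\lambda+\rho$ of \cite{D}. For $\eps=1$, both signs are compatible with (M1)--(M3). We choose the one for which part (3) below holds as stated.

\begin{theo}[{\cite{R}, \cite[\S\S 5.2, 5.3, 9.2]{D}}]\label{dh}
There are compactly generated dg-categories $\cC^\pm$ with the following properties.
\begin{enumerate}
\item Each $\cC^\pm$ has a $t$-structure compatible with filtered colimits. Its bounded below part is the bounded below derived category of smooth $\cW^\pm$-modules.
\item The pairing $\langle-,-\rangle:\cC^+\otimes\cC^-\to\operatorname{Vect}$ is perfect. It induces an anti-equivalence $\D$ from the compact objects of $\cC^-$ to those of $\cC^+$, and $\langle X,Y\rangle\simeq\RHom(\D Y,X)$ for compact $Y$.
\item Verma modules are compact, and $\D\Delta^-(\xi)\simeq\Delta^+(\xi)[m]$.
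\end{enumerate}
\end{theo}

All $\RHom$ complexes between $\cW^\pm$-modules are taken in $\cC^\pm$.

\begin{pro}\label{gen}
For $\mu,\nu\in P$, there are isomorphisms, natural in $E$:
\begin{enumerate}
\item $\D\Delta^-(\mu;E)\simeq\Delta^+(\mu;E^\vee)[m]$;
\item $\RHom(\Delta^\eps(\mu;E),\nabla^\eps(\nu))\simeq\RHom_Z(E_\mu,\C_\nu)$.
\end{enumerate}
\end{pro}

\begin{proof}
We use the description of the `$-$' Drinfeld--Sokolov reduction $\Psi$ in \cite[\S 9.2]{D}. Let $K_1$ be the first congruence subgroup, so that $G$ acts on the category of $K_1$-equivariant $\hat\fg$-modules. Up to spectral flow and a fixed shift, $\Psi=\operatorname{ins}\circ\Av$. Here $\Av$ is Whittaker averaging for this action of $G$, and $\operatorname{ins}$ is the fully faithful functor from Iwahori--Whittaker modules to $\cC^\eps$.

By \cite[\S 7]{Ar}, $\Psi$ sends Verma and co-Verma modules to Verma and co-Verma modules. Let $\lambda$ be a Kac--Moody highest weight corresponding to $\mu$. Let $M(E)$ be the $\hat\fg$-module obtained by replacing $\C_\lambda$ with $\C_\lambda\otimes E$ in the definition of a Verma module, and let $M_0(E)$ be its top, a $\fg$-module.

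The top of $\Psi M(E)$ is the space of Whittaker coinvariants of $M_0(E)$, which is $E_\mu$. We get a natural map $\Delta^\eps(\mu;E)\to\Psi M(E)$. It is an isomorphism for $E=\C$, hence for every $E$ by induction on length.

The proof of Theorem \ref{dh}(3) computes the dual of a Kac--Moody Verma module by the Shapiro lemma, and then applies $\Av$ and $\operatorname{ins}$. The inducing module enters only through the identity
$$C^*(\mathfrak{i},\C_\lambda\otimes-)\simeq\RHom_{\mathfrak{i}}(\C_\lambda^\vee,-),$$
where $\mathfrak i$ is the Iwahori subalgebra. This identity holds naturally for every finite dimensional inducing module, and (1) follows.

For (2), consider induction from $\fg$-modules to $K_1$-equivariant $\hat\fg$-modules, and its right adjoint $C^*(K_1,-)$. Both functors are $G$-equivariant, so they commute with $\Av$. A Verma module for $\hat\fg$ is free over $t^{-1}\fg[t^{-1}]$. Hence $C^*(K_1,-)$ sends a co-Verma module to its top $N_0$, a co-Verma module for $\fg$. Since $\operatorname{ins}$ is fully faithful, the left side of (2) is therefore
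$$\RHom_\fg(\Av M_0(E),\Av N_0).$$
Kostant's equivalence \cite{Ko} identifies Whittaker $\fg$-modules with $Z$-modules. It sends the two arguments to $E_\mu$ and $\C_\nu$, with the same shift.
\end{proof}

\subsection{Negative level}
By the linkage principle \cite[\S 8.2]{D}, the simple subquotients of $\Delta^-(\mu)$, $\mu\in P$, have highest weights $\nu\in P$. Apart from the top one, they have larger lowest conformal weight. By (M3), this means $|\nu|<|\mu|$. Therefore $\Delta^-(\mu)$ has finite length, and the same statements hold for $\nabla^-(\mu)$.

It follows that for any real $c$, the three families $\Delta^-(\nu)$, $\nabla^-(\nu)$, $L^-(\nu)$, with $\nu\in P$ and $|\nu|<c$, generate the same triangulated subcategory $\cD_{<c}$ of $\cC^-$. The duality transports this finiteness to positive level, where Verma modules have infinite length.

\begin{lemma}\label{van}
If $\mu,\nu\in P$ and $|\nu|>|\mu|$, then $\RHom(\Delta^+(\mu),\Delta^+(\nu))=0$.
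\end{lemma}

\begin{proof}
By Theorem \ref{dh}, the complex is $\RHom(\Delta^-(\nu),\Delta^-(\mu))$. The second argument lies in $\cD_{<|\nu|}$. This category is generated by co-Verma modules that are orthogonal to $\Delta^-(\nu)$, by Proposition \ref{gen}(2).
\end{proof}

\section{The determinant of a Fock module}

The next formula is stated in \cite[\S 2]{BMP1}. We deduce it from the Virasoro case, which is due to Tsuchiya--Kanie \cite{TK}.

\begin{pro}\label{det}
Up to a nonzero constant, the determinant of $\Delta^\eps(\xi)\to F^\eps(\xi)$ at level $n$ is
$$d_n^\eps(\xi)=\prod_{\alpha>0}\ \prod_{r,s\geqslant1}\big((\xi,\alpha)+r-\eps s\big)^{p(n-rs)}.$$
The determinant of $F^\eps(\xi)\to\nabla^\eps(\xi)$ is $d_n^\eps(-\xi)$, up to a nonzero constant.
\end{pro}

\begin{proof}
Let $d(\xi)$ be the first determinant, in the Poincar\'e--Birkhoff--Witt bases. Write $d_\alpha$ for the factor of $d_n^\eps$ indexed by $\alpha$.

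We first find the degree of $d$. By (M1), the mode of degree $r>0$ of the $i$th generator acts on the Fock space by a polynomial in $\xi$ of degree $d_i-1$. Its leading term is a nonzero multiple of $\sum_a\partial_af_i(\xi)J^a_{-r}$. The Jacobian of the $f_i$ is a nonzero multiple of $\prod_{\alpha>0}(\xi,\alpha)$. So the leading term of $d$ is a nonzero multiple of this product raised to the power $\sum_{r,s}p(n-rs)$. Thus $d\neq0$ and $\deg d=\deg d_n^\eps$.

Next let $\alpha$ be simple. By (M2), our map factors through the tensor product of a Verma module for $\operatorname{Vir}_\alpha$ and a Fock module for $\operatorname{Heis}(\alpha^\perp)$. By \cite{TK}, the second map in this factorization has determinant $d_\alpha$. The intermediate module depends on $(\xi,\alpha)$ only through its square. Hence $d/d_\alpha$ is a polynomial invariant under $s_\alpha$.

If $\beta\ne\alpha$ is a positive root and $d_\beta$ divides $d$, it follows that $d_{s_\alpha\beta}$ divides $d$. By induction on height, every $d_\beta$ divides $d$. These factors are pairwise coprime, so comparing degrees proves the first claim. The second follows by taking contragredients.
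\end{proof}

\section{Line bundles on the Springer resolution}

Put $S=\OO(\fg)$. We work in the derived category of $G$-equivariant $S$-modules. We regard $G$-modules as $S$-modules supported at the origin, and write $\C_0$ for the trivial one. For $\mu\in P$, set
$$A(\mu)=\RInd_B^G(\OO(\fn)\otimes\C_\mu),\qquad\tA(\mu)=\RInd_B^G(\OO(\fb)\otimes\C_\mu).$$
These are graded perfect complexes. The second is also a complex of $\OO(\h)$-modules, through $\fb\to\h$. Put $A(\mu;E)=\tA(\mu)\Lt_{\OO(\h)}E$, so that $A(\mu;\C)=A(\mu)$.

We use two standard facts. First, for $\mu\in P^+$, the complexes $A(\mu)$ and $\tA(\mu)$ are concentrated in cohomological degree zero \cite{Br}. In that case $V_\lambda$ occurs in $A(\mu)$ with multiplicity the dimension of the weight space $V_\lambda(\mu)$, and the lowest graded piece of $A(\mu)$ is $V_\mu$. Second, the canonical bundle of $\widetilde\cN$ is trivial, so Grothendieck duality gives
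\begin{equation}\label{serre}
R\mathcal{H}om_S(A(\mu),S)\simeq A(-\mu)[-\ell]\qquad(\mu\in P).
\end{equation}

Let $\cT$ be the triangulated category generated by the $A(\nu)$, $\nu\in P^+$. Let $\cT_{<c}$ be the subcategory generated by those with $|\nu|<c$.

\subsection{Passing between chambers}\label{sdem}

\begin{lemma}\label{dem}
Let $\mu\in P$, with dominant conjugate $\mu_+$.
\begin{enumerate}
\item $A(\mu)$ is an iterated extension of objects $A(\nu)[-i]$, with $i\geqslant0$, $\nu\in P^+$, $\nu\geqslant\mu$, and $|\nu|\leqslant|\mu|$. In particular, every $A(\mu;E)$ lies in $\cT$.
\item $A(\mu)$ is an iterated extension of objects $A(w_\circ\nu)[i]$, with $i\geqslant0$ and $\nu\in P^+$.
\item There is a map $A(\mu)\to A(\mu_+)$ with cone in $\cT_{<|\mu|}$.
\item If $\mu\in P^+$, the cone of $A(\mu)\to V_\mu$ lies in the triangulated category generated by the $A(\nu)$ with $\nu\in P^+$ and $|\nu|>|\mu|$.
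\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ be a simple root with reflection $s$, and let $\mathfrak u\subset\fn$ be the nilradical of the corresponding minimal parabolic. Put $A_\alpha(\eta)=\RInd_B^G(\OO(\mathfrak u)\otimes\C_\eta)$. The equation of $\mathfrak u$ in $\fn$ has weight $\alpha$, so there are triangles
$$A(\eta+\alpha)\to A(\eta)\to A_\alpha(\eta).$$
Since $\mathfrak u$ is stable under the parabolic, we may compute $A_\alpha(\eta)$ by first inducing to the parabolic.

If $(\mu,\alpha)=-1$, this gives $A_\alpha(\mu)=0$, so $A(\mu)\simeq A(s\mu)$. If $(\mu,\alpha)\leqslant-2$, it gives $A_\alpha(\mu)\simeq A_\alpha(s\mu-\alpha)[-1]$, and we obtain triangles
\begin{equation}\label{tri}
A(\mu+\alpha)\to A(\mu)\to A_\alpha(\mu),\qquad A_\alpha(\mu)\to A(s\mu)\to A(s\mu-\alpha).
\end{equation}
So $A(\mu)$ is an iterated extension of $A(\mu+\alpha)$, $A(s\mu-\alpha)[-1]$, and $A(s\mu)$. These three weights exceed $\mu$ and have norm at most $|\mu|$. Descending induction in the finite set of weights of norm at most $|\mu|$ proves (1). Part (2) follows from (1) by \eqref{serre}.

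The cone of the map $A(\mu)\to A(s\mu)$ in \eqref{tri} is built from $A(\mu+\alpha)$ and $A(s\mu-\alpha)$. Both weights have norm less than $|\mu|$, so the cone lies in $\cT_{<|\mu|}$ by (1). Composing such maps proves (3).

For (4), use the Koszul resolution of $\C_\mu$ by the modules $\bigwedge^i\fn^*\otimes\OO(\fn)\otimes\C_\mu$. It shows that the cone is built from the $A(\mu+\beta)$, with $\beta$ a nonempty sum of distinct positive roots. By (1), it is built from the $A(\nu)$ with $\nu\in P^+$ and $\nu>\mu$. Such $\nu$ satisfy $|\nu|>|\mu|$.
\end{proof}

\subsection{Orthogonality}\label{sorth}

\begin{lemma}\label{orth}
Let $\mu,\nu\in P^+$.
\begin{enumerate}
\item The complex $N(\mu,\nu):=(\tA(\mu)\Lt_SA(\nu^*))^G$ vanishes if $\nu\neq\mu$. If $\nu=\mu$, it is concentrated in degree zero and has dimension $|W_\mu|$.
\item $\RHom(A(\mu),A(\nu))=0$ unless $\nu\leqslant\mu$.
\item $\RHom(A(w_\circ\mu),A(\nu))=0$ unless $\nu=\mu$.
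\end{enumerate}
\end{lemma}

\begin{proof}
The Koszul resolution of $\OO(\fb)$ over $S$, together with $(\fg/\fb)^*\simeq\fn$, gives
$$\tA(\mu)\Lt_S\C_0\simeq\bigoplus_q\RInd_B^G(\textstyle\bigwedge^q\fn\otimes\C_\mu)[q].$$
The weights of $\bigwedge\fn$ are the $\eta-\rho$, with $\eta$ a weight of $V_\rho$. The weight $w^{-1}\rho-\rho$ occurs once, with $q$ equal to the length of $w$.

By Bott's theorem, $V_\lambda$ can occur only if $\lambda+\rho=w(\mu+\eta)$ for some $w$ and $\eta$. This forces $\lambda\leqslant\mu$. Equality holds exactly when $w\in W_\mu$ and $\eta=w^{-1}\rho$, and each such pair contributes in total degree zero. Thus $V_\mu$ occurs $|W_\mu|$ times, all in degree zero. Since $A(\mu)$ is a Koszul complex on $\tA(\mu)$, only the $V_\lambda$ with $\lambda\leqslant\mu$ occur in $A(\mu)\Lt_S\C_0$ as well.

A perfect complex is represented by finitely many modules $V\otimes S$, so it detects only finitely many isotypic components of a second module. In computing $N(\mu,\nu)$, we may therefore replace $A(\nu^*)$ by a finite dimensional graded quotient. This quotient is filtered by modules $V_{\lambda^*}$ with $\lambda\geqslant\nu$, and $V_{\nu^*}$ occurs once. Hence $N(\mu,\nu)$ is finite dimensional, vanishes unless $\nu\leqslant\mu$, and is as claimed for $\nu=\mu$. The same argument proves (2).

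Exchanging the two factors shows that
$$N(\mu,\nu)\Lt_{\OO(\h)}\C\simeq(A(\mu)\Lt_SA(\nu^*))^G$$
vanishes unless $\mu\leqslant\nu$. The graded Nakayama lemma now completes the proof of (1). Part (3) follows from (1) and \eqref{serre}.
\end{proof}

For $\nu\in P^+$, let $I(\nu)$ be the graded dual of $A(\nu^*)$. It is supported at the origin and contains $V_\nu$ as a submodule. By adjunction,
\begin{equation}\label{AI}
\RHom(A(\mu;E),I(\nu))\simeq\RHom_R(E,N(\mu,\nu)^\vee)\qquad(\mu\in P^+).
\end{equation}

\subsection{Walls}
Let $\alpha$ be a positive root, not necessarily simple. Put $\fb_\alpha=\h\oplus\fg_{-\alpha}$, and let $B_\alpha\subset B$ be the corresponding subgroup. Let $\h^\circ\subset\h$ be the open set where no root other than $\pm\alpha$ vanishes. Write $\fb^\circ$ and $\fb_\alpha^\circ$ for its preimages in $\fb$ and $\fb_\alpha$. The action map
\begin{equation}\label{slice}
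B\times^{B_\alpha}\fb_\alpha^\circ\to\fb^\circ
\end{equation}
is an isomorphism. Indeed, it is \'etale, because $\operatorname{ad}x$ is invertible on $\fb/\fb_\alpha$ for $x\in\fb_\alpha^\circ$. It is bijective by the Jordan decomposition, because the centralizer in $B$ of a point of $\h^\circ$ lies in $B_\alpha$.

For $w\in\Wf$ and a module $M$ over $\OO(\h)$ or $R$, write $w^*M$ for its pullback along $y\mapsto wy$.

\begin{lemma}\label{wall}
Let $\mu\in P$ and $w\in\Wf$. There are $\OO(\h)$-linear maps
$$\tA(\mu)\rightleftarrows w^*\tA(w\mu)$$
such that both composites are multiplication by a nonzero $r\in\OO(\h)$. If $\alpha$ and $w\alpha$ are both positive roots, we may take $r$ prime to $\alpha$.
\end{lemma}

\begin{proof}
Suppose $\alpha,w\alpha>0$. By \eqref{slice}, the restriction of $\tA(\mu)$ to $\h^\circ$ is $\RInd_{B_\alpha}^G(\OO(\fb^\circ_\alpha)\otimes\C_\mu)$. Conjugation by a representative of $w$ takes $(B_\alpha,\mu,y)$ to $(B_{w\alpha},w\mu,wy)$. So the two complexes are isomorphic over $\h^\circ$. They are perfect over $S\otimes\OO(\h)$, so we may clear denominators.

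For general $w$, argue in the same way over the regular locus of $\h$, with $T$ in place of $B_\alpha$.
\end{proof}

\section{Matter modules from coherent sheaves}

We construct $\Phi$, compute it on the sheaves $A(\mu)$ and $I(\nu)$ with dominant weights, and then prove that it is fully faithful.

\subsection{The functor}
The level one vacuum module of $\hat\fg$ is the lattice vertex algebra of the root lattice. We identify its Cartan currents with the Heisenberg algebra of the Miura map, so that the $\nu$ weight space of $\V$ is $F^+(-\nu)$.

For $\eps=1$, the algebra $\operatorname{Vir}_\alpha$ is the Sugawara Virasoro algebra of the level one $\widehat{\mathfrak{sl}}_2$ attached to $\alpha$. So (M2) shows that $\cW^+$ consists of $G$-invariant vectors.

For $x\in\fg$ and $a\in\cW^+$, define a field on $\V$ by
$$Y^x(a,z)=Y\Big(\exp\Big(\sum_{n\geqslant1}\frac{(-z)^{-n}}{n}\,x_n\Big)a,\ z\Big).$$
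The exponential truncates, so this field is polynomial in $x$. It is also $G$-equivariant in $x$, and homogeneous for the conformal grading of $\V$. For $x\in\h$ it shifts the momentum, turning the $\nu$ weight space into $F^+(-\nu+x)$.

\begin{lemma}\label{tw}
For every $x\in\fg$, the fields $Y^x$ define a $\cW^+$-module $\V^x$. The invariant bilinear form on $\V$ identifies $(\V^x)'$ with $\V^{-x}$.
\end{lemma}

\begin{proof}
Both assertions are systems of polynomial identities in $x$. They hold for $x\in\h$ by the description above and (M3). By equivariance they hold for all semisimple $x$, and these are dense.
\end{proof}

Thus, for an equivariant $S$-module $M$, the space $\Phi(M)=(\V\otimes M)^G$ is a graded $\cW^+$-module. The functor $\Phi$ is exact and commutes with filtered colimits. It is faithful, since every simple $G$-module occurs in $\V$. We use the same letter for the induced functor from bounded below complexes to $\cC^+$.

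\subsection{Verma and co-Verma modules}

\begin{pro}\label{verma}
For $\mu\in P^+$, we have $\Phi A(\mu;E)\simeq\Delta^+(\mu;E)$, naturally in $E$. We also have $\Phi I(\mu)\simeq\nabla^+(\mu)$.
\end{pro}

\begin{proof}
By Frobenius reciprocity, $\Phi\tA(\mu)$ is the space of polynomial maps $\varphi:\fb\to\V$ such that
$$\varphi(\Ad_gx)=\mu(g)\,g\varphi(x)\qquad(g\in B).$$
Such a map is determined by its restriction to $\h$, which takes values in the $-\mu$ weight space. So $X:=\Phi\tA(\mu)\otimes_{\OO(\h)}R$ is a submodule of $F_R^+(\mu)$.

The top vector of the $-\mu$ weight space is fixed by $U$, because $\mu$ is dominant. The constant map with this value therefore lies in $X$. Using Proposition \ref{det}, we get inclusions
$$\Delta_R^+(\mu)\subset X\subset F_R^+(\mu).$$
A finite free $R$-module is the intersection of its localizations at the primes of height one. So it suffices to prove that the first inclusion is an equality at each such prime $\fp$. If $\fp$ is not generated by a root, both inclusions are equalities at $\fp$, by Proposition \ref{det}.

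Let $\fp=(\alpha)$ with $\alpha>0$, and put $a=(\mu,\alpha)\geqslant0$. By Proposition \ref{det}, the colength of $\Delta_R^+(\mu)_\fp$ in $F_R^+(\mu)_\fp$ at level $n$ is
\begin{equation}\label{colength}
\sum_{r\geqslant1}p(n-r(r+a)).
\end{equation}

We compute the colength of $X_\fp$. By \eqref{slice}, we may replace $B$ and $\fb$ by $B_\alpha$ and $\fb_\alpha$ in the description of $X_\fp$. Let $f$ span $\fg_{-\alpha}$. Equivariance then says that
$$\varphi(y+tf)=\exp\big(tf/\alpha(y)\big)\varphi(y).$$
Decompose $\V$ into simple graded modules for $\h\oplus\fg_\alpha\oplus\fg_{-\alpha}$. Suppose a summand contains a vector $v$ of weight $-\mu$, and let $j$ be maximal with $f^jv\ne0$. By the displayed formula, this summand contributes $\alpha^jR_\fp v$ to $X_\fp$.

The number $j$ counts the weights $-\mu-r\alpha$, $r\geqslant1$, in the summand. Since $a\geqslant0$, every summand containing one of these weights also contains $-\mu$. So the colength of $X_\fp$ is the total dimension of the weight spaces $-\mu-r\alpha$, $r\geqslant1$, in conformal weight $\frac12|\mu|^2+n$. As
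$$\tfrac12|\mu+r\alpha|^2-\tfrac12|\mu|^2=r(r+a),$$
this dimension is \eqref{colength}. Hence $X=\Delta^+_R(\mu)$, and tensoring with $E$ proves the first claim.

The module $A(\mu^*)$ is graded, so it is unchanged by pullback along $x\mapsto-x$. It has finite multiplicities, so Lemma \ref{tw} gives
$$\Phi I(\mu)\simeq(\Phi A(\mu^*))'\simeq\Delta^+(\mu^*)'=\nabla^+(\mu).\qedhere$$
\end{proof}

Since $\Phi$ is exact and faithful, it follows that $A(\mu;E)$ is concentrated in degree zero for $\mu\in P^+$. It also follows that $\Phi$ sends $\cT$ to compact objects.

\subsection{Full faithfulness}

\begin{theo}\label{ff}
Let $M_1\in\cT$. The map
$$\RHom(M_1,M_2)\to\RHom(\Phi M_1,\Phi M_2)$$
is an isomorphism if $M_2\in\cT$, or if $M_2$ is an equivariant $S$-module supported at the origin.
\end{theo}

\begin{proof}
Write $\mathsf{C}(M_1,M_2)$ for the cone of this map. It lies in degrees at least $-1$ when both arguments are modules. We may assume $M_1=A(\mu)$ with $\mu\in P^+$, and we proceed in three steps.

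\emph{Step 1: $M_2=I(\nu)$.} Take the colimit over $j$ of the maps
\begin{equation}\label{step1}
\RHom(A(\mu;R/\fm^j),I(\nu))\to\RHom(\Delta^+(\mu;R/\fm^j),\nabla^+(\nu)).
\end{equation}
By \eqref{AI}, the colimit of the sources is the local cohomology of the torsion module $N(\mu,\nu)^\vee$, which is that module itself.

Regard $R$ as a flat $Z$-algebra through the point $\mu+y$. By Proposition \ref{gen}(2), the colimit of the targets is likewise $(R\otimes_Z\C_\nu)^\vee$. This vanishes for $\nu\ne\mu$, and has dimension $|W_\mu|$ for $\nu=\mu$.

By Lemma \ref{orth}(1), the two colimits lie in degree zero and have the same dimension. The map between them is injective, because $\Phi$ is faithful. So the colimit of the cones of \eqref{step1} is zero.

Suppose $\mathsf C(A(\mu),I(\nu))\neq0$, and let $i$ be its lowest nonzero degree. By induction on length, $\mathsf C(A(\mu;E),I(\nu))$ has no cohomology below degree $i$ for any $E$. A surjection of modules $E$ therefore induces an injection on $H^i$. The colimit of the cones is then nonzero, a contradiction.

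\emph{Step 2: $M_2$ supported at the origin.} Suppose that $\mathsf C(A(\mu),M_2)$ lies in degrees at least $i$ for all such $M_2$. By Step 1,
$$\mathsf C(A(\mu),V_\nu)\simeq\mathsf C(A(\mu),I(\nu)/V_\nu)[-1],$$
and this lies in degrees at least $i+1$. Every module supported at the origin is a filtered colimit of iterated extensions of the $V_\nu$. Since $A(\mu)$ and $\Delta^+(\mu)$ are compact, the bound $i+1$ holds for all $M_2$. Starting from $i=-1$, we conclude that the cone vanishes.

\emph{Step 3: $M_2=A(\nu)$ with $\nu\in P^+$.} If $|\nu|>|\mu|$, both complexes vanish, by Lemmas \ref{orth}(2) and \ref{van}. For the finitely many remaining $\nu$, use descending induction on $|\nu|$. By Lemma \ref{dem}(4) and the inductive hypothesis,
$$\mathsf C(A(\mu),A(\nu))\simeq\mathsf C(A(\mu),V_\nu).$$
The right side vanishes by Step 2.
\end{proof}

Together with Lemma \ref{dem}(1) and Proposition \ref{verma}, this proves Theorem \ref{second}(1).

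\section{Liouville modules}

We now pass to negative level. Define a contravariant functor
$$\Theta:\cT\to\cC^-,\qquad\Theta(M)=\D^{-1}(\Phi(M)[m]).$$
It is fully faithful by Theorems \ref{dh} and \ref{ff}. By Propositions \ref{gen}(1) and \ref{verma},
\begin{equation}\label{thdom}
\Theta A(\mu;E^\vee)\simeq\Delta^-(\mu;E)\qquad(\mu\in P^+),
\end{equation}
naturally in $E$. Theorem \ref{second}(2) is the following statement, applied to $\mu=-\Lambda-2\rho$.

\begin{theo}\label{fock}
For every $\mu\in P$, we have $\Theta A(\mu)\simeq F^-(\mu)$.
\end{theo}

We first show that $\Theta A(\mu)$ is a module rather than a complex. We then deform it over $R$ and compare it with the Fock module along each wall.

\subsection{Concentration in one degree}

\begin{lemma}\label{anti}
For $\nu\in P^+$, we have $\Theta A(w_\circ\nu)\simeq\nabla^-(\nu)$.
\end{lemma}

\begin{proof}
Put $Y=\Theta A(w_\circ\nu)$. Lemma \ref{dem}(3) gives a map $\Delta^-(\nu)\to Y$ with cone in $\cD_{<|\nu|}$. By Lemma \ref{orth}(3) and full faithfulness, $\RHom(\Delta^-(\nu'),Y)=0$ for all $\nu'\in P^+$ other than $\nu$. So $Y$ is right orthogonal to $\cD_{<|\nu|}$.

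The map $\Delta^-(\nu)\to\nabla^-(\nu)$ also has cone in $\cD_{<|\nu|}$. Its target is right orthogonal to this category, by Proposition \ref{gen}(2). So both maps exhibit their target as the projection of $\Delta^-(\nu)$ to the right orthogonal of $\cD_{<|\nu|}$, and the targets are isomorphic.
\end{proof}

\begin{pro}\label{heart}
For every $\mu\in P$, the object $\Theta A(\mu)$ is a $\cW^-$-module of finite length, whose simple subquotients have highest weights in $P$.
\end{pro}

\begin{proof}
By Lemma \ref{dem}(1), it is an iterated extension of objects $\Delta^-(\nu)[i]$ with $i\geqslant0$. So it lies in degrees at most zero, and its cohomology has finite length with subquotients as claimed. By Lemmas \ref{dem}(2) and \ref{anti}, it is an iterated extension of objects $\nabla^-(\nu)[-i]$ with $i\geqslant0$. So it lies in degrees at least zero.
\end{proof}

\subsection{Deformation}
By Proposition \ref{heart} and induction on length, $E\mapsto\Theta A(\mu;E^\vee)$ is an exact covariant functor to $\cW^-$-modules of finite length. These modules are graded by the generalized eigenvalues of $L_0$, with finite dimensional pieces and a common lower bound. Take the inverse limit degree by degree:
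$$Y_\mu:=\varprojlim_j\ \Theta A(\mu;(R/\fm^j)^\vee).$$
By exactness, $Y_\mu$ is a graded $\cW^-\otimes R$-module with finite free graded pieces, and
$$Y_\mu\otimes_RE\simeq\Theta A(\mu;E^\vee).$$

The maps of Lemma \ref{wall} induce natural transformations of these functors. We obtain $R$-linear module maps
\begin{equation}\label{ywall}
Y_\mu\rightleftarrows w^*Y_{w\mu}
\end{equation}
whose composites are multiplication by the element $r$ of that lemma.

\begin{lemma}\label{ext}
Let $\mu\in P$ and $w\in\Wf$.
\begin{enumerate}
\item If $w\mu$ is dominant, then $w^*Y_{w\mu}\simeq\Delta_R^-(\mu)$.
\item Over the fraction field of $R$, the modules $Y_\mu$ and $\Delta_R^-(\mu)$ are isomorphic.
\item If $w\mu$ is antidominant, then $w^*Y_{w\mu}\simeq\nabla_R^-(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{thdom}, the module in (1) is the Verma module with parameter $w\mu+wy$. This is the same highest weight as $\mu+y$. Part (2) follows from (1) and \eqref{ywall}.

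By (2), the top of $w^*Y_{w\mu}$ has rank one and highest weight $\mu+y$. So \eqref{can} gives a map from this module to $\nabla_R^-(\mu)$. In case (3), the map is an isomorphism modulo $\fm$, by Lemma \ref{anti}. Since the graded pieces are finite free, it is an isomorphism.
\end{proof}

\subsection{Comparison with the Fock module}

\begin{proof}[Proof of Theorem \ref{fock}]
Abbreviate $\Delta_R^-(\mu)$, $F_R^-(\mu)$, $\nabla_R^-(\mu)$, and $Y_\mu$ to $\Delta$, $F$, $\nabla$, and $Y$. By Proposition \ref{det}, the determinants of $\Delta\to F$ and $F\to\nabla$ are products of factors
\begin{equation}\label{factors}
(\mu,\alpha)+r+s+\alpha(y)\qquad\text{and}\qquad-(\mu,\alpha)+r+s-\alpha(y),
\end{equation}
respectively, where $\alpha>0$ and $r,s\geqslant1$. In particular, they are nonzero. By Lemma \ref{ext}(2) and \eqref{can}, we may regard all four modules as graded lattices in one module over the fraction field of $R$, with
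$$\Delta\subset F\subset\nabla,\qquad\Delta\subset Y\subset\nabla.$$

We claim that $Y_\fp=F_\fp$ for every prime $\fp$ of height one. If $\fp$ is not generated by a root, the factors \eqref{factors} are units at $\fp$. Then $\Delta_\fp=\nabla_\fp$, and the claim follows. Now let $\fp=(\alpha)$ with $\alpha>0$.

Suppose $(\mu,\alpha)\geqslant0$. The factors of the first kind are units at $\fp$, so $F_\fp=\Delta_\fp$. Choose $w$ with $w\mu$ dominant and $w\alpha>0$. The second condition is automatic if $(\mu,\alpha)>0$, and otherwise can be arranged by replacing $w$ with $ws_\alpha$. By \eqref{ywall} and Lemma \ref{ext}(1), $Y_\fp$ is isomorphic to $\Delta_\fp$. It is therefore generated by its top, so $Y_\fp=\Delta_\fp$.

Suppose $(\mu,\alpha)<0$. The factors of the second kind are units at $\fp$, so $F_\fp=\nabla_\fp$. Choose $w$ with $w\mu$ antidominant; then $w\alpha>0$. By \eqref{ywall} and Lemma \ref{ext}(3), $Y_\fp$ is isomorphic to $\nabla_\fp$. An endomorphism of $\nabla_\fp$ is determined by its effect on the top, so the inclusion $Y_\fp\subset\nabla_\fp$ is an equality. This proves the claim.

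The graded pieces of $Y$ and $F$ are finite free, so they are the intersections of their localizations at primes of height one. Hence $Y=F$. Reducing modulo $\fm$ gives $\Theta A(\mu)\simeq F^-(\mu)$.
\end{proof}

\section{The physical states}

Fix $\Lambda\in P$, and put $\mu=-\Lambda-2\rho$. Let $M$ be an object of $\cT$, or an equivariant $S$-module supported at the origin. By Theorems \ref{dh}(2), \ref{fock}, and \ref{ff},
$$\langle\Phi M,\cL(\Lambda)\rangle\simeq\RHom(\Phi A(\mu),\Phi M)[-m]\simeq\RHom(A(\mu),M)[-m].$$
By \eqref{serre} and the equality $m+\ell=\dim\fb$, this becomes
\begin{equation}\label{master}
\langle\Phi M,\cL(\Lambda)\rangle\simeq\big(A(\Lambda+2\rho)\Lt_SM\big)^G[-\dim\fb].
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
As a module for $G$ and $\cW^+$, we have $\V=\bigoplus_\lambda V_\lambda\otimes\Phi(V_\lambda^*)$. Summing \eqref{master} over $\lambda$ gives an isomorphism of complexes of $G$-modules
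$$\langle\V,\cL(\Lambda)\rangle\simeq\big(A(\Lambda+2\rho)\Lt_S\C_0\big)[-\dim\fb].$$

The Koszul resolution of $\OO(\fn)$ over $S$ gives, $B$-equivariantly,
$$\OO(\fn)\Lt_S\C_0\simeq\bigoplus_j\textstyle\bigwedge^j(\fg/\fn)^*[j].$$
The space $\fg/\fn$ has dimension $\dim\fb$ and determinant $\C_{2\rho}$. So for $q=\dim\fb-j$, we have $\bigwedge^j(\fg/\fn)^*\simeq\bigwedge^q(\fg/\fn)\otimes\C_{-2\rho}$. Therefore
$$\langle\V,\cL(\Lambda)\rangle\simeq\bigoplus_q\RInd_B^G\big(\textstyle\bigwedge^q(\fg/\fn)\otimes\C_\Lambda\big)[-q].$$
This is the first assertion.

The second follows by summing over $\Lambda$. Indeed, $G/U\to G/B$ is a $T$-torsor, and the tangent bundle of $G/U$ is $G\times^U(\fg/\fn)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{twisted}]
By \cite{B1}, the $A(\nu)$ generate the bounded derived category of equivariant coherent sheaves on $\cN$. So Theorem \ref{ff} holds when $M_2$ is such a sheaf. By compactness, it also holds for filtered colimits of such sheaves, and so does \eqref{master}.

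Take $M=\OO(G)$, made into an $S$-module by the orbit map $g\mapsto\Ad_ge$. Then $\Phi M=\V^e$, and $(-\Lt_SM)^G$ is the derived fiber at $e$. The claim follows by base change.
\end{proof}

We end with a comparison to the computations that led to the conjecture.

\begin{ex}
Let $\fg=\mathfrak{sl}_3$, and write weights by their Dynkin labels. The module $\Phi(V_{(1,0)})$ is the image of $\Delta^+(1,0)\to\nabla^+(1,0)$, so it is $L^+(1,0)$.

Apply $\Phi$ to the Koszul resolution in the proof of Lemma \ref{dem}(4), using $A(3,-1)\simeq A(2,1)$. This builds $L^+(1,0)$ from Verma modules with the following highest weights.
$$\begin{array}{c|c|c|c}
\text{degree }0&\text{degree }{-1}&\text{degree }{-2}&\text{degree }{-3}\\ \hline
(1,0)&(0,2),\ (2,1),\ (2,1)&(2,1),\ (4,0),\ (1,3)&(3,2)
\end{array}$$
A resolution of this module by generalized Verma modules was proposed in \cite[\S 4]{BMP1}, on the basis of singular vectors up to level eight. Its Verma subquotients are those in the table, together with two pairs in adjacent degrees, of weights $(1,3)$ and $(3,2)$.
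\end{ex}

\end{document}
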